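\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\FF}{\mathcal F}
\newcommand{\HH}{\mathcal H}
\newcommand{\BB}{\mathcal B}
\newcommand{\GG}{\mathcal G}
\newcommand{\e}{\varepsilon}
\newcommand{\Gsp}{\Gamma^{\mathrm{sp}}}
\newcommand{\Gcsp}{\Gamma^{\mathrm{csp}}}

\begin{document}

\title[An $h$-principle for pre-symplectic manifolds]
{An $h$-principle for closed pre-symplectic manifolds\\ and coisotropic immersions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We reduce to homotopy theory the existence problem for closed pre-symplectic and locally conformal pre-symplectic manifolds of corank at least three. Firstly, we prove that Thurston's $h$-principle for foliations holds for transversely symplectic and transversely conformally symplectic foliations whose leaves have dimension at least three. Secondly, we deduce a necessary and sufficient condition for a closed manifold to admit a coisotropic immersion of codimension at least three into a given symplectic manifold. Finally we return to Zambon's torus and show that both statements are false in corank two.
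\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Coisotropic submanifolds interpolate between Lagrangian submanifolds and hypersurfaces. At these two extremes, the Gromov--Lees and Smale--Hirsch theorems tell us which closed manifolds can be immersed in a given symplectic manifold. In between, the coisotropic condition in codimension $p$ is a nonlinear system of $p(p-1)/2$ equations for $p$ functions, and each solution carries the following intrinsic structure.

\begin{defn}[\cite{LO}]
A \emph{locally conformal pre-symplectic} (l.c.p-s.) manifold is a triple $(Y,\omega,b)$ in which $b$ is a closed one-form, $\omega$ is a two-form of constant rank $2k$, and
$$
d^b\omega:=d\omega+b\wedge\omega=0 .
$$
It is \emph{pre-symplectic} if $b=0$. The number $p=\dim Y-2k$ is its \emph{corank}.
\end{defn}

The kernel of $\omega$ is tangent to the $p$-dimensional \emph{null foliation}. By Gotay \cite{Go} and L\^e--Oh \cite{LO}, pre-symplectic and l.c.p-s. manifolds are exactly the coisotropic submanifolds of symplectic and of locally conformal symplectic manifolds, and the corank is the codimension.

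Zambon \cite{Z} and Oh--Park \cite{OP} found that deformations of coisotropic submanifolds are obstructed. L\^e and Oh \cite{LO} set out to compare the global geometry of coisotropic submanifolds in the two categories, and showed that Zambon's obstruction survives the passage to the larger one. In this paper we take up the global question that comes before deformation theory: \emph{which closed manifolds carry these structures at all?}

There is a necessary condition. The null foliation defines a Haefliger structure with symplectic, or conformally symplectic, transition maps, and $TY$ maps onto its normal bundle. We call such a pair a \emph{formal structure} (Definition \ref{def:formal}). On open manifolds the condition is sufficient, by Haefliger's theorem \cite{H}. On closed manifolds, McDuff \cite{Mc} solved the existence problem for pre-symplectic forms of corank one, where the rank condition is open and convex integration applies. In corank zero with nonzero Lee class $[b]$, existence is due to Eliashberg--Murphy \cite{EMu} and Bertelson--Meigniez \cite{BM}. For foliations without a transverse structure there is Thurston's theorem \cite{T}, but its proof inserts spiralling leaves and does not preserve a transverse volume. We know of no earlier general existence theorem for closed pre-symplectic manifolds of higher corank.

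\begin{thm}\label{thm:main}
Let $Y$ be a compact manifold of dimension $2k+p$, where $k\ge1$ and $p\ge3$, and let $A\supset\partial Y$ be a closed subset, possibly empty. Every formal pre-symplectic (resp. l.c.p-s.) structure of rank $2k$ on $Y$ that is genuine near $A$ is homotopic, relative to $A$, to a genuine pre-symplectic (resp. l.c.p-s.) structure.
\end{thm}

In terms of differential forms, the theorem says that closedness of $Y$ imposes no extra condition.

\begin{cor}\label{cor:forms}
Let $Y$ be closed, let $\sigma$ be a two-form of constant rank $2k$ with $2\le 2k\le\dim Y-3$, and let $a\in H^2(Y;\R)$. The following are equivalent.
\begin{enumerate}
\item $\sigma$ is homotopic, through forms of rank $2k$, to a closed form in the class $a$.
\item The same is true of the pull-backs of $\sigma$ and $a$ to $Y\times\R$.
\item There is a symplectic Haefliger structure on $Y$ with class $a$ whose normal bundle is isomorphic to the symplectic vector bundle $(TY/\ker\sigma,\sigma)$.
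\end{enumerate}
\end{cor}

Condition (3) accounts for the known restrictions, such as $a^{k+1}=0$ and Bott's vanishing theorem. It holds whenever the bundle and the class are pulled back from a symplectic $2k$-manifold. Combining it with a theorem of Gromov, we obtain the coisotropic counterpart of the Gromov--Lees theorem.

\begin{thm}\label{thm:immersions}
Let $(X,\omega_X)$ be a symplectic manifold of dimension $2n$, and let $Y$ be a closed manifold of dimension $n+k$, where $1\le k\le n-3$. Let $\Psi:TY\to TX$ be a bundle monomorphism with coisotropic image, covering $f:Y\to X$. Then $\Psi$ is homotopic, through such monomorphisms, to the differential of a coisotropic immersion if and only if $\sigma=\Psi^*\omega_X$ and $a=f^*[\omega_X]$ satisfy condition \textup{(3)} above.
\end{thm}

For example, every closed parallelizable manifold whose dimension lies between $n+1$ and $2n-3$ has a coisotropic immersion in $\C^n$, and $S^7$ carries closed two-forms of constant rank $2$ and of constant rank $4$ (Corollary \ref{cor:examples}). The bound on the corank is sharp: all three statements above fail for $p=2$, in every rank (Theorem \ref{thm:two}).

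The plan of first wrinkling a Haefliger structure and then filling in the wrinkles comes from Eliashberg and Mishachev's proof of Thurston's theorem \cite{EM3}. Our filling has three steps. We trade the singular points for singular submanifolds along which the problem has corank one (section \ref{sec:functions}). This step is related to Asimov's round handles \cite{A}, to the cut-and-paste description of surgery in \cite{KKNO}, and to Meigniez's Morse-theoretic treatment of codimension one \cite{Me}. We then remove the singular submanifolds by adding an explicit closed two-form (section \ref{sec:filling}). These two steps may change the formal class, and we cancel the error by inserting copies of the filling and of its mirror image (section \ref{sec:proof}).

\section{Formal l.c.p-s. structures}\label{sec:formal}

Throughout the paper $q=2k\ge2$, $m=q+p$, and $\omega_0$ is the standard symplectic form on $\R^q$. Let $\Gsp$ be the groupoid of germs of diffeomorphisms of $\R^q$ that preserve $\omega_0$. Let $\Gcsp$ be the groupoid of germs that multiply $\omega_0$ by a positive constant. Both have the sheaf topology, and $\Gamma$ denotes either of them.

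We recall from \cite{H} that a \emph{$\Gamma$-structure} $\HH$ on a space is represented by an open cover $\{U_i\}$ and continuous maps
$$
f_i:U_i\to\R^q,\qquad \gamma_{ij}:U_i\cap U_j\to\Gamma,
$$
where $\gamma_{ij}(z)$ is a germ taking $f_j(z)$ to $f_i(z)$ and $\gamma_{ij}\gamma_{jl}=\gamma_{il}$. The differentials of these germs define the \emph{normal bundle} $\nu\HH$. A $\Gsp$-structure is also called a \emph{symplectic Haefliger structure}. Its normal bundle is a symplectic vector bundle.

\begin{defn}\label{def:formal}
A \emph{formal pre-symplectic} (resp. \emph{l.c.p-s.}) \emph{structure} of rank $q$ on $Y$ is a pair $(\HH,\Phi)$, where $\HH$ is a $\Gsp$-structure (resp. $\Gcsp$-structure) and $\Phi:TY\to\nu\HH$ is a bundle epimorphism. It is \emph{genuine} on an open set if the $f_i$ are smooth there and $\Phi$ is given by the $df_i$.

A \emph{homotopy} of formal structures is a $\Gamma$-structure on $Y\times[0,1]$ together with an epimorphism from the pull-back of $TY$ onto its normal bundle. It is \emph{relative to $A$} if it is stationary near $A$.
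\end{defn}

For a genuine structure the forms $f_i^*\omega_0$ define a pre-symplectic form, resp. an l.c.p-s. structure up to the rescaling $(\omega,b)\sim(e^g\omega,b-dg)$. By Darboux's theorem this correspondence is bijective, and we identify the two notions.

Every $\Gamma$-structure on a manifold $Y$ is the pull-back, by a continuous map $f:Y\to E$, of the null foliation of a pre-symplectic (resp. l.c.p-s.) manifold $(E,\omega_E,b_E)$ of rank $q$. One obtains $E$ by gluing neighborhoods of the graphs of the $f_i$ \cite{H}. In the symplectic case we call $f^*[\omega_E]\in H^2(Y;\R)$ the \emph{class} of $\HH$. It is a homotopy invariant. In the conformal case the same holds for the Lee class $f^*[b_E]$ and, up to a positive factor, for the twisted class $f^*[\omega_E]$.

A single map $f:Y\to\R^q$ and an epimorphism $\Phi:TY\to\R^q$ define a formal pre-symplectic structure, which we denote by $(f,\Phi)$.

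\section{Normal forms of singularities}\label{sec:normal}

For $0\le s\le p$ and $(y,z,x)\in\R^{q-1}\times\R\times\R^p$, put
\begin{align*}
Q_s(x)&=-x_1^2-\dots-x_s^2+x_{s+1}^2+\dots+x_p^2,\\
F_s(z,x)&=z^3-3z+Q_s(x),\\
w_s(y,z,x)&=\bigl(y,\ z^3+3(|y|^2-1)z+Q_s(x)\bigr).
\end{align*}
Let $I=[-1,1]\times\{0\}\subset\R^{1+p}$ and $D=\{|y|^2+z^2\le1,\ x=0\}\subset\R^m$. The critical points of $F_s$ are the ends of $I$, and the singular set of $w_s$ is $\partial D$.

The \emph{regularized differential} $d_Rw_s$ is obtained from $dw_s$ by adding to the entry $3(|y|^2+z^2-1)$ a nonnegative function, supported in a small neighborhood of $D$, that makes this entry positive on $D$. It is an epimorphism, and its homotopy class does not depend on the function chosen.

A \emph{wrinkle} is a map of the form $\psi\circ w_s\circ\varphi^{-1}$, where $\varphi$ is an embedding of a neighborhood of $D$ and $\psi$ is an embedding of a neighborhood of $w_s(D)$ in $\R^q$. A \emph{double fold} is a map of the form $\psi\circ(\mathrm{id}\times F_s)\circ\varphi^{-1}$, where $\varphi$ is an embedding of a neighborhood of $S^{q-1}\times I$ and $\psi$ is an immersion of a neighborhood of $S^{q-1}\times[-2,2]$ in $\R^q$. We use two published results.

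\begin{thm}\label{thm:wrinkling}
Let $U$ be an $m$-manifold with $m>q$, let $f:U\to\R^q$ be a map, and let $\Phi:TU\to\R^q$ be an epimorphism that equals $df$ outside a compact set $C$. Let $C'$ be a compact neighborhood of $C$.
\begin{enumerate}
\item \textup{(Eliashberg--Mishachev \cite[Theorem 1.5A]{EM1})} There is a map $g$, equal to $f$ outside $C'$, which is a submersion apart from finitely many wrinkles with disjoint domains, and for which $d_Rg$ is homotopic to $\Phi$ through epimorphisms fixed outside $C'$. One can take $g$ arbitrarily $C^0$-close to $f$ and the wrinkles arbitrarily small.
\item \textup{(Eliashberg--Galatius--Mishachev \cite[section 2]{EGM})} There is a map, equal to $f$ outside $C'$, which is a submersion apart from finitely many double folds with disjoint domains.
\end{enumerate}
\end{thm}

We also need to create a wrinkle inside a trivial fibration. Put
$$
w_s^+(y,z,x)=\bigl(y,\ z^3+3(|y|^2+1)z+Q_s(x)\bigr).
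$$
The map $(w_s^+,x):\R^m\to\R^q\times\R^p$ is a diffeomorphism, so $w_s^+$ is a trivial fibration.

\begin{lem}\label{lem:birth}
There is a map $\widehat w_s:\R^m\to\R^q$ with singular set $\partial D$, which equals $w_s$ near $D$ and $w_s^+$ outside a compact set, and such that $d_R\widehat w_s$ is homotopic to $dw_s^+$ by a compactly supported homotopy of epimorphisms.

Likewise, there is a function $\widehat F_s$ on $\R^{1+p}$ with exactly two critical points, which equals $F_s$ near $I$ and $z^3+3z+Q_s(x)$ outside a compact set.
\end{lem}

\begin{proof}
Let $\chi:[0,\infty)\to[0,1]$ be nonincreasing and compactly supported, with $\chi=1$ on $[0,2]$ and $|\chi'|\le1/2$. Set $\widehat w_s=(y,u)$, where
$$
u=z^3+3(|y|^2+1)z-6z\,\chi(|y|^2+z^2)\,\chi(|x|)+Q_s(x).
$$
We have $\partial_zu\ge3(|y|^2+z^2-1)$. Hence the $z$-entry of $d_R\widehat w_s$ is positive wherever $|y|^2+z^2>1$ or $x=0$.

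At the remaining points $|z|\le1$ and $x\ne0$. There
$$
|\nabla_xu-\nabla Q_s|\le6\,|\chi'(|x|)|<2|x|=|\nabla Q_s|,
$$
so $\langle\nabla_xu,\nabla Q_s\rangle>0$. The same two inequalities hold for $dw_s^+$ on the same two sets. Thus the linear homotopy from $d_R\widehat w_s$ to $dw_s^+$ consists of epimorphisms. The estimates also show that the singular set is $\partial D$. For the last assertion take $\widehat F_s=u|_{y=0}$.
\end{proof}

\section{Functions with fibred critical set}\label{sec:functions}

This section involves no symplectic geometry. Let $G$ be a smooth function on a manifold of dimension $N\ge3$.

\begin{defn}
A \emph{fibred critical submanifold} of $G$ is a closed submanifold $K$ of codimension two with a tubular neighborhood $K\times D^2$ on which $G$ is the pull-back of a function on $D^2$ whose only critical point is $0$.

A compact set $C$ is \emph{removable} if, for every sufficiently small open neighborhood $O$ of $C$, we can change $G$ on a compact subset of $O$ so that its critical set in $O$ becomes a finite disjoint union of fibred critical submanifolds.
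\end{defn}

Each modification below is supported away from the fibred critical submanifolds created earlier, so these remain fibred. Note that if $G$ depends only on $(z,|x|)$, where $(z,x)\in\R\times\R^{N-1}$, then an isolated critical point in the half-plane $|x|>0$ gives a fibred critical sphere $S^{N-2}$.

An \emph{ascending arc} from one nondegenerate critical point to another is a smooth arc such that $G$ has positive derivative along its interior, and which near each end runs along a coordinate axis of a Morse chart.

\begin{lem}\label{lem:sign}
Suppose that $G=\epsilon|u|^2+Q(v)$ near the origin of $\R^j\times\R^{N-j}$, where $\epsilon=\pm1$ and $Q$ is a nondegenerate diagonal quadratic form. By a change in an arbitrarily small neighborhood, we can replace this critical point by
\begin{enumerate}
\item a critical point at the origin, near which $G=\mathrm{const}-\epsilon|u|^2+Q(v)$, and
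\item a critical sphere $S^{j-1}\subset\R^j\times0$, with a neighborhood $S^{j-1}\times D^{N-j+1}$ on which $G$ is pulled back from a Morse function on $D^{N-j+1}$.
\end{enumerate}
The sign of the derivative of $G$ along each $v$-axis is unchanged.
\end{lem}

\begin{proof}
Choose a compactly supported even function $\beta$ such that $t^2+\beta(t)$ equals $1-t^2$ near $0$ and has exactly one positive critical point, a nondegenerate minimum. Let $\chi$ be a cut-off function with small support that equals $1$ near $0$. Add to $G$ the function
$$
\epsilon\,\delta^2\beta(|u|/\delta)\,\chi(|v|).
$$
Its $v$-derivative is $O(\delta^2)$ and vanishes for $v$ near $0$. For small $\delta$ all critical points therefore lie in $\{v=0\}$, and the assertions follow.
\end{proof}

The next lemma is a form of Morse's cancellation theorem. Ordinary cancellation needs the second descending branch of the index one point to fall below the minimum, which is impossible in a thin neighborhood of the arc. Fibred critical spheres provide the missing room.

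\begin{lem}\label{lem:cancel}
An ascending arc from a critical point $a$ of index $0$ to a critical point $c$ of index $1$ is removable.
\end{lem}

\begin{proof}
Prolong the arc slightly along the axes beyond both ends, and let $o$ be its new end beyond $c$. The function decreases from $c$ to $o$. Near $o$ choose coordinates
$$
(\xi,h)\in\{\xi\in\R^{N-1}:|\xi|<2\}\times(G(o)-\e,G(o)+\e)
$$
in which $G=h$ and the arc is $\{\xi=\xi_0,\ h\ge G(o)\}$, with $|\xi_0|=1$. Change $G$ on a compact subset of $\{\xi\neq0\}$ in this chart to a function of $(|\xi|,h)$ that still has positive $h$-derivative along the arc, but takes a value less than $G(a)$ at $o$. For a generic choice, the new critical set consists of fibred spheres, and they miss the arc.

Write the restriction of $G$ to the prolonged arc as $\phi(z)$, $z\in[z_0,z_1]$, where $z_1$ corresponds to $o$. Then $\phi'<0$ near both ends, and $\phi(z_1)<\phi(z_0)$.

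There are coordinates $(z,x)$ near the arc in which $G=\phi(z)+|x|^2$. Near $a$ and $c$ they are given by the Morse charts. After reflecting one coordinate if necessary, extend $x$ to a submersion to $\R^{N-1}$ that is defined near the whole arc and vanishes on it. Where $\phi'\ne0$, define $z$ by $\phi(z)=G-|x|^2$.

On a thin cylinder $[z_0,z_1]\times\{|x|\le\delta\}$, replace $G$ by a smooth function of $(z,|x|^2)$ that agrees with $G$ near the boundary and has negative $z$-derivative on the whole axis. This is possible because $\phi(z_1)<\phi(z_0)$. There are no critical points on the axis, so for a generic choice the critical set in the cylinder consists of fibred spheres.
\end{proof}

\begin{lem}\label{lem:circle}
Suppose that on $S^1\times D^{N-1}$ the function $G$ is pulled back from a function $g$ on $D^{N-1}$ with a nondegenerate critical point at $0$. Then $S^1\times0$ is removable.
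\end{lem}

\begin{proof}
We use induction on $N$. For $N=3$ the circle is already fibred.

Let $N>3$. Apply Lemma \ref{lem:sign} with $j=2$ to pairs of negative squares of $g$, until the origin has index $0$ or $1$. Remove the circles created in $D^{N-1}$ by the induction hypothesis. If the index is $1$, apply Lemma \ref{lem:sign} to the $N-2$ positive squares. This turns the origin into a maximum and creates a sphere $S^{N-3}$, which is fibred in $D^{N-1}$. Products of fibred critical submanifolds with $S^1$ are fibred. After changing the sign of $G$ if necessary, we are thus left with the case $g(v)=\mathrm{const}+|v|^2$.

Add $\delta\chi(|v|)\cos\theta$ to $G$, where $\theta\in S^1$, $\chi$ is a cut-off function and $\delta$ is small. The circle breaks into two critical points, of indices $0$ and $1$. Half of the circle is an ascending arc between them, and Lemma \ref{lem:cancel} applies.
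\end{proof}

\begin{lem}\label{lem:parity}
An ascending arc from a critical point of even index to a critical point of odd index is removable.
\end{lem}

\begin{proof}
The arc leaves the first point along a positive axis and enters the second along a negative axis. At each end, the number of negative squares among the other coordinates is therefore even. Change their signs in pairs by Lemma \ref{lem:sign}. The arc remains ascending and misses the new circles, which we remove by Lemma \ref{lem:circle}. The indices are now $0$ and $1$, and Lemma \ref{lem:cancel} applies.
\end{proof}

\begin{prop}\label{prop:segment}
If $p\ge3$, then for every $s$ the segment $I\subset\R^{1+p}$ is removable for the function $F_s$.
\end{prop}

\begin{proof}
The segment is an ascending arc from $a=(1,0)$ to $c=(-1,0)$. These points have indices $s$ and $s+1$ and values $-2$ and $2$. If $s$ is even, we use Lemma \ref{lem:parity}. If $s=p$, we apply Lemma \ref{lem:cancel} to $-F_s$. So assume that $s$ is odd and $s<p$. We shall create two more critical points, pair one with $a$ and the other with $c$.

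The coordinate $x_1$ is negative for $Q_s$ and $x_p$ is positive. For small $\e>0$ put
$$
o_-=(1,\e e_1),\qquad o_+=(-1,\e e_p),
$$
so that $F_s(o_\pm)=\pm(2+\e^2)$. The function increases along the straight segments $[o_-,a]$ and $[c,o_+]$. On the segment $[o_-,o_+]$, parametrized by $t\in[0,1]$, it equals
$$
z^3-3z+\e^2(2t-1),\qquad z=1-2t,
$$
and this has positive derivative. Hence $[o_-,o_+]$ lies in the interior of a box $D^p\times[h_0,h_1]$ on which $F_s$ is the second projection.

Choose a small open disc $D'\subset D^p$ such that $D'\times[h_0,h_1]$ misses $[o_-,a]$ and $[c,o_+]$. In $D'\times(h_0,h_1)$ insert the function $\widehat F_2$ of Lemma \ref{lem:birth}, composed with a suitable increasing diffeomorphism $\R\to(h_0,h_1)$. We get a function $G$ with two new critical points $a'$ and $c'$, of indices $2$ and $3$, such that
$$
G(a')<G(o_-),\qquad G(c')>G(o_+).
$$

Between the values $G(a')$ and $G(c')$, the restriction of $G$ to the box is a trivial fibration. Its fibre is obtained from $D^p$ by surgery on a circle, so it is \emph{connected because $p\ge3$}. We can therefore leave $a'$ along a positive axis and reach $o_-$ with $G$ increasing all the way. In the same manner we can go from $o_+$ to $c'$, arriving along a negative axis.

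Adding the segments $[o_-,a]$ and $[c,o_+]$ and rounding the corners, we obtain ascending arcs from $a'$ to $a$ and from $c$ to $c'$. They are disjoint, since they lie in $\{G\le-2\}$ and $\{G\ge2\}$. Each goes from a point of even index to a point of odd index, so Lemma \ref{lem:parity} removes both. The whole construction takes place in an arbitrarily small neighborhood of $I$.
\end{proof}

\section{Pre-symplectic filling of double folds}\label{sec:filling}

The reason for introducing fibred critical submanifolds is the following formula.

\begin{lem}\label{lem:formula}
Let $\Sigma$ be a manifold of dimension $q-1$, let $J$ be an open interval, and let $\Omega$ be a symplectic form on $\Sigma\times J$. Suppose that the critical set of $G:O\to J$ consists of fibred critical submanifolds $K_1,\dots,K_l$, with disjoint neighborhoods $K_i\times D^2$ and projections $\pi_i:K_i\times D^2\to D^2$. Let $\mu$ be a two-form with compact support in the interior of $D^2$ and with $\mu(0)\ne0$. Then
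\begin{equation}\label{eq:formula}
\omega=(\mathrm{id}\times G)^*\Omega+\sum_i\pi_i^*\mu
\end{equation}
is a closed two-form of constant rank $q$ on $\Sigma\times O$.
\end{lem}

\begin{proof}
Since $K_i$ is closed, $\pi_i^*\mu$ extends by zero to a smooth closed form. So $\omega$ is closed. Outside the sets $\Sigma\times K_i\times D^2$, it is the pull-back of $\Omega$ by a submersion and has rank $q$.

On $\Sigma\times K_i\times D^2$ write $G=g\circ\pi_i$. There $\omega$ is the pull-back, by the projection, of the form
$$
\overline\omega=(\mathrm{id}\times g)^*\Omega+\mu
$$
on $\Sigma\times D^2$. This manifold has odd dimension $q+1$, so $\overline\omega$ has rank at most $q$.

Where $dg\ne0$, choose a vector $\xi$ tangent to $D^2$ with $dg(\xi)\ne0$. On $T\Sigma\oplus\R\xi$ the form $\mu$ vanishes and the first term is nondegenerate, so the rank is $q$. At $0\in D^2$, the form $\overline\omega$ is the direct sum of $\mu(0)$ and the restriction of $\Omega$ to the hypersurface $\Sigma\times\{g(0)\}$. Its rank is $2+(q-2)=q$.
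\end{proof}

We can now solve the local extension problem, so far with no control of the homotopy class.

\begin{prop}\label{prop:filling}
Let $p\ge3$, and let $(f,\Phi)$ be a formal structure on an $m$-manifold $U$ with $\Phi=df$ outside a compact set. Then $U$ carries a pre-symplectic form of rank $q$ that equals $f^*\omega_0$ outside a compact set.
\end{prop}

\begin{proof}
By Theorem \ref{thm:wrinkling} (2), we may assume that $f$ is a submersion apart from disjoint double folds. Near one of them,
$$
f^*\omega_0=(\mathrm{id}\times F_s)^*\Omega\quad\text{on } S^{q-1}\times O .
$$
Here $\Omega=\psi^*\omega_0$ is symplectic on $S^{q-1}\times J$, the open interval $J$ contains $[-2,2]$, and $O$ is a small connected neighborhood of $I$ with $F_s(\overline O)\subset J$.

Proposition \ref{prop:segment} gives a function $G$ on $O$ that equals $F_s$ outside a compact set and has only fibred critical submanifolds. We compose it with an embedding $\R\to J$ that is the identity on $F_s(\overline O)$, so that it takes values in $J$. Now replace $f^*\omega_0$ by \eqref{eq:formula} near each double fold.
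\end{proof}

\section{Correction of the formal class; proof of the main theorem}\label{sec:proof}

Let $p\ge3$. Let $\alpha$ and $\beta$ be formal pre-symplectic structures on an oriented open $m$-ball $U$ that agree outside a compact set. They have a \emph{difference class} $d(\alpha,\beta)$, which lies in an abelian group $\Pi$ depending only on $p$ and $q$. We recall its definition in the Appendix. It has the following properties.
\begin{enumerate}
\item[(D1)] $d(\alpha,\beta)=0$ if and only if $\alpha$ and $\beta$ are joined by a compactly supported homotopy.
\item[(D2)] $d(\alpha,\beta)+d(\beta,\gamma)=d(\alpha,\gamma)$.
\item[(D3)] The class is invariant under orientation preserving diffeomorphisms. If $\alpha$ and $\beta$ agree outside a compact subset of a smaller open ball, it can be computed in that ball.
\item[(D4)] Reversing the orientation replaces $d(\alpha,\beta)$ by $\tau d(\alpha,\beta)$, where $\tau$ is an involution of $\Pi$.
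\item[(D5)] For every $\eta\in\Pi$, the element $\eta+\tau\eta$ has finite order.
\end{enumerate}
The first four are standard obstruction theory, and (D5) is Lemma \ref{lem:torsion}.

Fix an open round ball $B\subset\R^q$. Let $\omega_P$ be the pull-back of $\omega_0$ to the box $P=B\times\R^p$. Define $\GG_B\subset\Pi$ to be the set of classes $d(\omega,\omega_P)$, where $\omega$ runs over the pre-symplectic forms of rank $q$ on $P$ that equal $\omega_P$ outside a compact set.

\begin{lem}\label{lem:group}
The set $\GG_B$ is a $\tau$-invariant subgroup of $\Pi$.
\end{lem}

\begin{proof}
Translations and reflections of $\R^p$ preserve $\omega_P$. After a translation, any two modifications of $\omega_P$ are supported in disjoint balls and can be made together. So $\GG_B$ is closed under addition by (D2) and (D3). A reflection shows that it is $\tau$-invariant. If $\eta\in\GG_B$, then $l(\eta+\tau\eta)=0$ for some $l\ge1$ by (D5). Hence $-\eta=(l-1)\eta+l\,\tau\eta$ lies in $\GG_B$.
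\end{proof}

\begin{prop}\label{prop:local}
Let $(f,\Phi)$ be a formal structure on $\R^m$ with $\Phi=df$ outside a compact set. Then it is joined to a genuine pre-symplectic structure by a compactly supported homotopy of formal pre-symplectic structures.
\end{prop}

\begin{proof}
Choose a large closed ball $C'$ whose interior contains the compact set. Outside $C'$ choose an open set $P\cong B\times\R^p$ on which $f$ is the projection to a round ball $B\subset\R^q$.

By Theorem \ref{thm:wrinkling} (1), the structure $(f,\Phi)$ is homotopic, with support in $C'$, to $(g,d_Rg)$, where the only singularities of $g$ are wrinkles $\psi_i\circ w_{s_i}\circ\varphi_i^{-1}$. We take the wrinkles so small, and $g$ so close to $f$, that the image of each lies in a translate $B_i$ of $B$.

The set
$$
w_{s_i}(D)=\{(y,u):|y|\le1,\ |u|\le2(1-|y|^2)^{3/2}\}
$$
is star-shaped. So $\R^q$ embeds in any neighborhood of it by a radial map that is the identity near it. We may therefore assume that $\psi_i$ is an embedding of all of $\R^q$ in $B_i$. Choose disjoint open balls $U_i\supset\varphi_i(D)$ in $C'$, so small that
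$$
g\circ\varphi_i=\psi_i\circ\widehat w_{s_i}\quad\text{on }\varphi_i^{-1}(U_i).
$$
We take the regularization of $dg$ to be supported in these balls.

By Proposition \ref{prop:filling}, each $U_i$ carries a pre-symplectic form $\omega_i$ of rank $q$ that equals $g^*\omega_0$ outside a compact set. Together with $g^*\omega_0$, these forms define a genuine structure $\omega'$ on $\R^m$. By (D1)--(D3),
$$
d\bigl(\omega',(f,\Phi)\bigr)=\sum_i\eta_i,\qquad\text{where }\ \eta_i=d\bigl(\omega_i,(g,d_Rg)|_{U_i}\bigr).
$$

We claim that $\eta_i\in\GG_B$. Consider on $\R^m$ the formal structure
$$
\bigl(\psi_i\circ\widehat w_{s_i},\ d\psi_i\circ d_R\widehat w_{s_i}\bigr).
$$
By Lemma \ref{lem:birth}, it is homotopic with compact support to the genuine structure $\omega_i^+=(\psi_i\circ w_{s_i}^+)^*\omega_0$. It is genuine outside a compact subset of $\varphi_i^{-1}(U_i)$, and on that ball it is the pull-back of $(g,d_Rg)$. Replace it there by $\varphi_i^*\omega_i$. The result is a genuine structure whose difference class with $\omega_i^+$ is $\eta_i$ or $\tau\eta_i$, depending on whether $\varphi_i$ preserves orientation.

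The map $(\psi_i\circ w_{s_i}^+,x)$, followed by the translation taking $B_i$ to $B$, is an open embedding $\R^m\to P$ that pulls $\omega_P$ back to $\omega_i^+$. So this modification can be made inside $P$. Since $\GG_B$ is $\tau$-invariant, the claim follows.

By Lemma \ref{lem:group}, the class $-\sum_i\eta_i$ lies in $\GG_B$. As $\omega'=\omega_P$ on $P$, we can change $\omega'$ inside $P$ to a genuine structure $\omega$ with $d(\omega,\omega')=-\sum_i\eta_i$. Then $d(\omega,(f,\Phi))=0$, and (D1) finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Represent the $\Gamma$-structure by a map $f:Y\to E$ as in section \ref{sec:formal}. Triangulate $Y$ so finely that $f$ maps each simplex into a Darboux chart of the null foliation of $E$, and that the formal structure is genuine near the union $A'$ of the simplices meeting $A$.

Transversality to a foliation of $E$ is an open differential relation, invariant under diffeomorphisms of $Y$. Such a relation satisfies the relative, $C^0$-dense $h$-principle near any polyhedron of positive codimension (Gromov; see \cite[section 7.2]{EM}). After a homotopy relative to $A'$, the formal structure is therefore genuine near $A'$ and near the $(m-1)$-skeleton, and each simplex is still mapped into a chart.

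On the interior of each remaining $m$-simplex, the structure is now given by a single map to $\R^q$ and an epimorphism, and it is genuine outside a compact set. We apply Proposition \ref{prop:local} to each of these interiors. Since $\Gsp\subset\Gcsp$, this proves the theorem in both cases.
\end{proof}

\section{Coisotropic immersions and concordance}\label{sec:applications}

\begin{proof}[Proof of Corollary \ref{cor:forms}]
Clearly (1) implies (2). Given (2), the null foliation on $Y\times\R$ restricts to a $\Gsp$-structure on $Y\times0$ as required in (3).

Given (3), let $\Phi$ be the composition $TY\to TY/\ker\sigma\cong\nu\HH$, and apply Theorem \ref{thm:main} to $(\HH,\Phi)$. Along the homotopy, pull back the symplectic form of the normal bundle by the epimorphism. This gives a path of forms of rank $2k$, which we may take smooth, from $\sigma$ to a pre-symplectic form $\omega$. We have $[\omega]=a$ because the class of a $\Gsp$-structure is a homotopy invariant.
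\end{proof}

To pass to immersions we use the following result. In it the form on the source is given in advance and is allowed to be degenerate.

\begin{thm}[Gromov {\cite[3.4.2 (A)]{Gr}}; see also {\cite[Chapter 16]{EM}}]\label{thm:gromov}
Let $(X,\omega_X)$ be symplectic, and let $\omega$ be any closed two-form on a manifold $Y$ with $\dim Y<\dim X$. Let $\Psi:TY\to TX$ be a monomorphism with $\Psi^*\omega_X=\omega$, covering a map $f$ with $f^*[\omega_X]=[\omega]$. Then $\Psi$ is homotopic, through such monomorphisms, to the differential of an immersion that pulls $\omega_X$ back to $\omega$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:immersions}]
A subspace of dimension $n+k$ in a symplectic vector space of dimension $2n$ is coisotropic exactly when the restricted form has rank $2k$. A homotopy from $\Psi$ to the differential of a coisotropic immersion thus gives condition (1) of Corollary \ref{cor:forms}, and hence (3).

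Conversely, (3) gives a path $\sigma_t$ of forms of rank $2k$ from $\Psi^*\omega_X$ to a closed form $\omega$ in the class $f^*[\omega_X]$. The general linear group acts transitively on the skew forms of a given rank. So there is a path of automorphisms $\Theta_t$ of $TY$ with $\Theta_0=\mathrm{id}$ and $\Theta_t^*\sigma_0=\sigma_t$. Each $\Psi\circ\Theta_t$ has coisotropic image, and Theorem \ref{thm:gromov} applies to $\Psi\circ\Theta_1$.
\end{proof}

\begin{cor}\label{cor:examples}
Let $Y$ be a closed manifold and let $k\ge1$.
\begin{enumerate}
\item Suppose that $Y$ has $2k\le\dim Y-3$ pointwise independent vector fields. Then for every closed one-form $b$, including $b=0$, there is a one-form $\lambda$ such that $d^b\lambda$ has constant rank $2k$.
\item If $m\geq 4k$, the sphere $S^m$ carries a closed two-form of constant rank $2k$ if and only if it has $2k$ pointwise independent vector fields.
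\item If $Y$ is parallelizable and $n<\dim Y\le2n-3$, then $Y$ has a coisotropic immersion in every symplectic manifold of dimension $2n$.
\end{enumerate}
\end{cor}

\begin{proof}
(1) Let $\lambda_0$ be the radial primitive of $\omega_0$. On $E=Y\times\R^q$ the form $d^b\lambda_0$ has constant rank $q$. Indeed, where $b=dg$, the form $e^gd^b\lambda_0$ is the pull-back of $\omega_0$ by $(y,v)\mapsto e^{g(y)/2}v$. The zero section gives a $\Gcsp$-structure with trivial normal bundle, Lee class $[b]$ and twisted class zero. The vector fields give an epimorphism onto its normal bundle. Apply Theorem \ref{thm:main}, and rescale the result so that its Lee form is $b$.

(2) In this range a field of $2k$-planes on $S^m$ exists only if there are $2k$ independent vector fields \cite[section 27]{St}. Conversely, if the vector fields exist then $m$ is odd. Hence $m-2k\ge3$, and (1) applies.

(3) Apply Theorem \ref{thm:immersions} to a constant map $f$ and a constant $\Psi$. The $\Gsp$-structure defined by a constant map to $\R^q$ satisfies condition (3) of Corollary \ref{cor:forms}.
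\end{proof}

Call two structures on $Y$ \emph{concordant} if their pull-backs to the two ends of $Y\times[0,1]$ extend to a structure of the same rank on $Y\times[0,1]$. In contrast with the deformations studied in \cite{Z,OP,LO}, concordances meet only homotopical obstructions.

\begin{cor}
Two pre-symplectic (resp. l.c.p-s.) structures of corank at least two on a closed manifold are concordant whenever they are homotopic as formal structures.
\end{cor}

\begin{proof}
A homotopy that is stationary near its ends is a formal structure on $Y\times[0,1]$. It has corank at least three and is genuine near the boundary, so Theorem \ref{thm:main} applies.
\end{proof}

\section{Corank two; Zambon's torus}\label{sec:zambon}

Let $Y=T^{2k}\times T^2$, and let $\omega_Z$ be the pull-back of the standard symplectic form on $T^{2k}$. This is the coisotropic zero section of $X=T^{2k}\times T^*T^2$, and for $k=1$ it is Zambon's example \cite{Z}. We use the following consequence of Connes' index theorem for measured foliations \cite{Co}; see also Candel \cite{Ca}.

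\begin{thm}[Connes]\label{thm:connes}
Let $\FF$ be an oriented two-dimensional foliation of a closed manifold with an invariant transverse measure. If the Euler class of $T\FF$ is positive on the Ruelle--Sullivan class of the measure, then some leaf is a sphere.
\end{thm}

\begin{thm}\label{thm:two}
For every $k\ge1$, Corollary \ref{cor:forms}, Theorem \ref{thm:immersions} and the pre-symplectic case of Theorem \ref{thm:main} fail in corank two for the manifolds $Y$ and $X$ above.
\end{thm}

\begin{proof}
Let $\xi$ be the pull-back of $TS^2$ by $Y\to T^2\to S^2$, where the second map has degree one. The bundle $\xi\oplus\R$ is trivial, so there is an orientation preserving isomorphism $TY\cong\R^{2k}\oplus\xi$. Let $\Phi$ be the projection to the first summand. Together with the $\Gsp$-structure of $\omega_Z$, whose normal bundle is trivial, it is a formal structure. In particular $\sigma=\Phi^*\omega_0$ and $a=[\omega_Z]$ satisfy condition (3) of Corollary \ref{cor:forms}.

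Suppose that $\sigma$ is homotopic, through forms of rank $2k$, to a closed form $\omega$ in the class $a$. The null foliation $\FF$ of $\omega$ has the invariant transverse volume $\omega^k$, and $T\FF\cong\xi$ as oriented bundles. The value of the Euler class on the Ruelle--Sullivan class is
$$
\int_Y e(\xi)\wedge\omega^k=2\int_{T^{2k}}\omega_Z^k>0 .
$$
By Theorem \ref{thm:connes} there is a leaf $S\cong S^2$, and then $\langle e(\xi),[S]\rangle=2$. This contradicts $\pi_2(Y)=0$, and so Theorem \ref{thm:main} and Corollary \ref{cor:forms} fail.

Finally, $\xi\otimes\C$ is pulled back from a complex bundle on $T^2$ with $c_1=0$, so it is trivial. Thus $\R^{2k}\oplus\xi$ embeds as a coisotropic subbundle of $TX|_Y=\C^k\oplus\C^2$. The resulting monomorphism $\Psi$ covers the zero section and satisfies $\Psi^*\omega_X=\sigma$. By the previous paragraph, it is not homotopic to the differential of a coisotropic immersion.
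\end{proof}

\begin{rem}
This obstruction matches the one step in section \ref{sec:functions} that needs $p\ge3$: surgery on a circle disconnects $D^2$ by splitting off a sphere. If the Lee class is nonzero, $\omega^k$ need not define an invariant measure, and the argument does not apply. We leave open whether Theorem \ref{thm:main} holds in corank two in that case.
\end{rem}

\section{Appendix}

\subsection{Difference classes}

Let $B\Gsp$ be Haefliger's classifying space \cite{H}, with universal normal bundle $\nu$. Let $\BB\to B\Gsp$ be the bundle of epimorphisms $\R^m\to\nu$. Its fibre is homotopy equivalent to $V=SO(m)/SO(p)$. On an $m$-manifold with trivialized tangent bundle, formal pre-symplectic structures and their relative homotopies are classified by maps to $\BB$.

The space $B\Gsp$ is simply connected. Indeed, its fundamental group is generated by the path components of $\Gsp$. Every symplectic germ extends to a compactly supported symplectomorphism of $\R^q$, so it lies in the component of the identity germs. For $p\ge3$ the fibre $V$ is simply connected too. Hence so is $\BB$, and base points play no role. We put $\Pi=\pi_m(\BB)$.

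Given $\alpha$ and $\beta$ as in section \ref{sec:proof}, choose an oriented trivialization of $TU$, which is unique up to homotopy. Take a closed ball whose interior contains the compact set outside which $\alpha$ and $\beta$ agree. Their classifying maps on this ball glue to a map $S^m\to\BB$, whose class is $d(\alpha,\beta)$. Properties (D1)--(D3) are the usual ones for the difference of two maps.

Let $r$ be the reflection in the last coordinate of $\R^m$, and let $\rho:\BB\to\BB$ be precomposition with $r$. Reversing the orientation of $U$ reverses that of $S^m$ and changes the trivialization by $r$. This gives (D4), with $\tau=-\rho_*$.

\subsection{The action of a reflection}

\begin{lem}\label{lem:torsion}
For every $\eta\in\Pi$, the element $\zeta=\eta+\tau\eta=\eta-\rho_*\eta$ has finite order.
\end{lem}

\begin{proof}
On the fibre $V$, the map $\rho$ is induced by conjugation with $r\in O(p)\subset O(m)$. The ring $H^*(BSO(l);\Q)$ is a polynomial ring on Pontryagin classes and, for even $l$, the Euler class. A reflection fixes the Pontryagin classes. So conjugation by a reflection acts trivially on $\pi_j(SO(l))\otimes\Q$ unless $j=l-1$.

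Since $p<m$, it follows that $\rho$ acts trivially on both ends of the exact sequence
$$
\pi_m(SO(m))\otimes\Q\longrightarrow\pi_m(V)\otimes\Q\longrightarrow\pi_{m-1}(SO(p))\otimes\Q .
$$
Being an involution, it also acts trivially on the middle term.

The map $\rho$ covers the identity of $B\Gsp$, so $\zeta$ comes from $\pi_m(V)$. Hence $\rho_*\zeta=\zeta$ in $\Pi\otimes\Q$. On the other hand $\rho_*\zeta=-\zeta$ by the definition of $\zeta$. Therefore $\zeta$ vanishes in $\Pi\otimes\Q$.
\end{proof}

\end{document}
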